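\documentclass{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{op}[theorem]{Open Questions}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\Cr}{\mathcal{C}}
\newcommand{\Ar}{\mathcal{A}}
\newcommand{\vPhi}{\vec{\Phi}}
\newcommand{\vPsi}{\vec{\Psi}}
\newcommand{\vII}{\vec{\mathrm{I\!I}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\g}{\nabla}
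\newcommand{\geu}{g_{\mathrm{eucl}}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\Imm}{\mathrm{Imm}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}

\title{Weak immersions with second fundamental form in $L^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study immersions of $n$-manifolds into $\R^d$ under the sole assumption that the second fundamental form is bounded in $L^n$. For every $n\geq2$, a geodesic ball on which this norm is small carries an almost isometric chart of definite size, and every weak immersion of class $W^{2,n}$ can be reparametrized so that its metric is continuous. In particular, graphs of $W^{2,n}$ functions are Lipschitz manifolds. For $n\geq3$ we prove weak sequential compactness, with removable singularities and a bubble tree which recovers the domain as a connected sum. It follows that a bound on this norm leaves only finitely many closed connected manifolds, and finitely many immersions up to reparametrization and regular homotopy. Martino and Rivi\`ere obtained continuity of the metric and compactness in even dimensions from a bound in $W^{\frac n2-1,2}$, using harmonic coordinates. We show that such coordinates can degenerate in $L^n$, and replace them by coordinates built from a theorem of Bourgain and Brezis.
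\end{abstract}

\section{Introduction}

The simplest scale-invariant measure of the bending of an immersion $\vPhi\colon\Sigma^n\to\R^d$ is the $L^n$-norm of its second fundamental form $\vII_{\vPhi}$. Since this quantity does not depend on the parametrization, it gives no control on the map $\vPhi$ until suitable coordinates have been found. This paper constructs such coordinates in every dimension and codimension, and uses them to describe how sequences with bounded $L^n$-norm degenerate. Manifolds are smooth and without boundary. They need not be orientable.

For $n=2$ the theory is classical. Toro \cite{Toro94} proved that surfaces with second fundamental form in $L^2$, and in particular graphs of $W^{2,2}$ functions, have local bi-Lipschitz parametrizations. M\"uller--\v{S}ver\'ak \cite{MS} and H\'elein \cite{Helein} showed that isothermal coordinates provide such parametrizations, with a continuous metric. Sequences with bounded energy lead to bubble trees of branched immersions, see for instance Mondino--Rivi\`ere \cite{MoRi}. The relevant class of maps, introduced by Rivi\`ere for surfaces, is defined in \cite{MR1,MR2} as follows.

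\begin{defi}
Let $(\Sigma^n,h)$ be a closed Riemannian manifold and $d>n$. The space $\I_{k,p}(\Sigma;\R^d)$ of weak immersions consists of the maps $\vPhi\in W^{k+2,p}(\Sigma;\R^d)$ for which $g_{\vPhi}\coloneqq\vPhi^*\geu$ satisfies $c^{-1}h\leq g_{\vPhi}\leq c\,h$ almost everywhere, for some $c>0$.
\end{defi}

For $n\geq3$, a bound on $\vII_{\vPhi}$ in $L^p$ with $p>n$ gives local graphs of uniform size, and Breuning \cite{Breuning} extended Langer's compactness theorem \cite{Langer} to this case. When $p=n$ the Gauss map is only controlled in $BMO$, and there are no such graphs. Semmes \cite{Semmes} obtained bi-H\"older parametrizations of hypersurfaces whose Gauss map is small in $BMO$. Toro \cite{Toro95} obtained bi-Lipschitz ones under a square-summability condition on the flatness at successive scales, whereas an $L^n$ bound only controls the sum of $n$-th powers.

The closest results to ours are those of Martino and Rivi\`ere \cite{MR1,MR2}. For $n\geq4$ even, they prove that every $\vPhi\in\I_{\frac n2-1,2}$ has an atlas of harmonic coordinates in which $g_{\vPhi}$ is continuous, and that the resulting $C^1$ structure is diffeomorphic to the given one \cite[Theorem 1.2]{MR2}. They also prove compactness away from finitely many points \cite[Theorem 1.3]{MR2} under a bound on
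\begin{equation}\label{eq:MR}
\sum_{i=0}^{\frac n2-1}\int_\Sigma|\g^i\vII_{\vPhi}|^{\frac n{i+1}}\,d\vol_{g_{\vPhi}}.
\end{equation}
Their coordinates have since been used in the regularity theory of scale-invariant curvature energies \cite{Lan}. The method relies on the embedding of $W^{\frac n2-1,2}$ into the Lorentz space $L^{(n,2)}$. The case of a bound in $L^n$ is listed as open in the introduction of \cite{MR2}.

We treat that case: only the term $i=0$ of \eqref{eq:MR} is kept, and $n$ may be odd. Our first result concerns the differential structure.

\begin{theorem}\label{th:atlas}
Let $\Sigma$ be a closed manifold of dimension $n\geq2$ and let $\vPhi\in\I_{0,n}(\Sigma;\R^d)$. There is a bi-Lipschitz homeomorphism $F\colon\Sigma\to\Sigma$, as close to the identity in $C^0$ as we wish, such that $F$ and $F^{-1}$ are of class $W^{2,n}$, the map $\vPhi\circ F$ lies in $\I_{0,n}(\Sigma;\R^d)$, and the metric $g_{\vPhi\circ F}$ is continuous.
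\end{theorem}

Composing the smooth charts of $\Sigma$ with $F$, we get an atlas with smooth transition maps in which $g_{\vPhi}$ is continuous, and $F$ is a diffeomorphism from the given structure to the new one. Unlike the harmonic atlas of \cite{MR2}, this atlas involves choices. Harmonicity has to be given up: by Proposition \ref{pr:harmonic}, bi-Lipschitz harmonic coordinates may fail to exist even if $\vII_{\vPhi}\in L^{(n,q)}$ for all $q>2$.

The second result is quantitative. It requires no assumption on the volume, the topology or the boundary of the ball.

\begin{theorem}\label{th:chart}
Let $d>n\geq2$. There exist $\eps_0,C_0>0$ depending only on $n$ and $d$ with the following property. Let $\vPhi\colon\Sigma^n\to\R^d$ be a smooth immersion and let $B=B_{g_{\vPhi}}(x,R)$ be a relatively compact geodesic ball such that $\eps\coloneqq\|\vII_{\vPhi}\|_{L^n(B)}\leq\eps_0$. Then there is a smooth embedding $\vp\colon\B^n(0,R/2)\to B$ with $\vp(0)=x$ and
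\[
\|g_{\vPhi\circ\vp}-\geu\|_{L^\infty}+\|D^2(\vPhi\circ\vp)\|_{L^n}\leq C_0\,\eps .
\]
Moreover, $\vPhi\circ\vp$ is a $(1+C_0\eps)$-bi-Lipschitz embedding into $\R^d$.
\end{theorem}

This extends Toro's theorem on graphs to every dimension.

\begin{corollary}\label{cor:graphs}
Let $n\geq 2$ and let $u$ be a real function of class $W^{2,n}_{\loc}$ on an open subset of $\R^n$. For every $\Lambda>1$, each point of the graph of $u$ has a neighbourhood in the graph which is $\Lambda$-bi-Lipschitz to a Euclidean ball.
\end{corollary}

We turn to sequences. Their domains are allowed to vary.

\begin{theorem}\label{th:compactness}
Let $d>n\geq3$. Let $\vPhi_k\colon\Sigma_k\to\R^d$ be smooth immersions of closed connected $n$-manifolds with
\begin{equation}\label{eq:energy}
\int_{\Sigma_k}|\vII_{\vPhi_k}|^n\,d\vol_{g_{\vPhi_k}}\leq E,
\end{equation}
translated and dilated so that $0\in\vPhi_k(\Sigma_k)$ and $\diam\,\vPhi_k(\Sigma_k)=1$. Up to a subsequence, there exist
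\begin{itemize}
\item a nonempty closed smooth manifold $(\Sigma_\infty,h)$, possibly disconnected, and a finite set $S\subset\Sigma_\infty$,
\item a weak immersion $\vPhi_\infty\in\I_{0,n}(\Sigma_\infty;\R^d)$,
\item open sets $\Omega_k$ exhausting $\Sigma_\infty\setminus S$ and smooth embeddings $F_k\colon\Omega_k\to\Sigma_k$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item We have $c^{-1}h\leq g_{\vPhi_k\circ F_k}\leq c\,h$ and $\|\vPhi_k\circ F_k\|_{W^{2,n}(\Omega_k)}\leq c$ with $c$ independent of $k$. The maps $\vPhi_k\circ F_k$ converge to $\vPhi_\infty$ weakly in $W^{2,n}_{\loc}(\Sigma_\infty\setminus S)$, hence locally uniformly.
\item We have $\vol_{g_{\vPhi_k}}(\Sigma_k)\to\vol_{g_{\vPhi_\infty}}(\Sigma_\infty)$, and $\vPhi_k(\Sigma_k)\to\vPhi_\infty(\Sigma_\infty)$ in the Hausdorff distance.
\item The map $\vPhi_\infty$ is a bi-Lipschitz embedding near every point of $\Sigma_\infty$, including those of $S$.
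\end{enumerate}
\end{theorem}

Here the convergence is expressed through parametrizations, where \cite{MR2} uses the Gromov--Hausdorff distance. By Theorem \ref{th:atlas}, the limit metric is continuous on all of $\Sigma_\infty$ after a reparametrization. Under the stronger bound \eqref{eq:MR}, the limit has in addition the higher regularity obtained in \cite{MR2}, which we do not address.

Martino and Rivi\`ere ask how the topology of the limit is related to that of the domain, and what happens at small scales near the singularities \cite[Open Questions 1.4]{MR2}. The next theorem describes both.

\begin{theorem}\label{th:bubbles}
In Theorem \ref{th:compactness}, the subsequence can be chosen so that there exist $\beta>0$, a finite tree $\Tr$ with root $o$, and, for each vertex $v$, points $p_k^v\in\R^d$, scales $s_k^v>0$, a possibly disconnected smooth $n$-manifold $\Sigma_v$ and a map $\vPhi_v\colon\Sigma_v\to\R^d$ locally of class $\I_{0,n}$, with the following properties.
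\begin{enumerate}
\item At the root, $(p_k^o,s_k^o,\Sigma_o,\vPhi_o)=(0,1,\Sigma_\infty,\vPhi_\infty)$. If $v$ has parent $v^-$, then $t_k^v\coloneqq s_k^v/s_k^{v^-}\to0$, and $\Sigma_v$ is the union of a compact set and finitely many ends $\{z\in\R^n:|z|>1/\beta\}$. Each end is paired with a coordinate ball $\{|z|<\beta\}$ in $\Sigma_{v^-}$. All these balls and ends have disjoint closures.
\item There is a diffeomorphism $F_k\colon M_k\to\Sigma_k$, where $M_k$ is obtained from $\bigsqcup_v\Sigma_v$ as follows. In each pair, the point $z$ of the end is identified with the point $t_k^vz$ of the ball for $1/\beta<|z|<\beta/t_k^v$, and the rest of the end and of the ball is removed. We call this annulus a neck.
\item Let $S_v$ be the set of centres of the balls in $\Sigma_v$. The maps $\vPhi_k^v\coloneqq(\vPhi_k\circ F_k-p_k^v)/s_k^v$ converge to $\vPhi_v$ weakly in $W^{2,n}_{\loc}(\Sigma_v\setminus S_v)$.
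\item On each neck, in the coordinate $z$ of the end of $\Sigma_v$, we have
\[
\tfrac12\,\geu\leq g_{\vPhi_k^v}\leq2\,\geu,\qquad\int|D^2\vPhi_k^v|^n\,dz\leq C(n,d)\,E .
\]
\end{enumerate}
\end{theorem}

Close up each $\Sigma_v$ by adding one point to each end. Item 2 then says that $\Sigma_k$ is a smooth connected sum of the components so obtained and of finitely many $\s^{n-1}$-bundles over $\s^1$. In particular, each component of $\Sigma_\infty$ is a connected summand of $\Sigma_k$.

\begin{corollary}\label{cor:finite}
Let $d>n\geq3$ and $E>0$. Up to diffeomorphism, only finitely many closed connected $n$-manifolds have an immersion into $\R^d$ with $\int|\vII|^n\,d\vol\leq E$. Up to diffeomorphisms of the domain, these immersions fall into finitely many regular homotopy classes.
\end{corollary}

Finiteness theorems of this kind were known under a volume bound and a bound on $\vII$ in $L^\infty$ \cite{Corlette,Cooper} or in $L^p$ with $p>n$ \cite{Breuning}. For $p=n$, Ding and Zhang \cite{DZ} recently proved diffeomorphism finiteness for complete \emph{minimal} submanifolds with bounded volume ratios. The exponent $n$ cannot be lowered, since a summand attached at a small scale costs arbitrarily little in $L^p$ when $p<n$.

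\medskip
The main tool is a theorem of Bourgain and Brezis \cite{BB}: a $1$-form whose differential is small in $L^n$ is \emph{uniformly} close to an exact form, although $W^{1,n}$ does not embed in $L^\infty$. Following H\'elein \cite{Helein} and Martino--Rivi\`ere \cite{MR1}, we look for coordinates whose differentials are close to a well-chosen coframe. In those works the coordinates solve elliptic equations. For $n\geq3$, this is where the Lorentz exponent $2$ is needed. We use the Bourgain--Brezis solution instead. It turns a family of small charts into a chart of twice the size, with no loss in the constants, and Theorem \ref{th:chart} follows by induction on the scale.

The same construction replaces $\vPhi$ by an immersion of the same manifold, with almost the same metric, whose second fundamental form is bounded \emph{pointwise}. This reduces Theorems \ref{th:compactness} and \ref{th:bubbles} to smooth compactness. The necks are analysed through the convexity of the squared distance, as is customary for minimal submanifolds \cite{Anderson,CKM}. The decomposition into finitely many bodies and necks is in the spirit of Anderson--Cheeger \cite{AC}.

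\begin{op}
\begin{enumerate}
\item How does the number of manifolds in Corollary \ref{cor:finite} grow with $E$? Our proof gives no explicit bound.
\item Is there a version of Theorem \ref{th:chart} for varifolds with density ratio close to one and only the mean curvature small in $L^n$? For $n=2$ this is due to Bi and Zhou \cite{BZ}.
\end{enumerate}
\end{op}

\subsubsection*{Organization of the paper.}
Section \ref{sec:setting} collects the results that we quote and three short lemmas. Theorem \ref{th:chart} and Corollary \ref{cor:graphs} are proved in Section \ref{sec:chart}, and Theorem \ref{th:atlas} in Section \ref{sec:atlas}. Section \ref{sec:extrinsic} deals with volume growth and necks. The remaining statements are proved in Section \ref{sec:closure}.

\section{Geometric and analytic setting}\label{sec:setting}

\subsection{Notations}

We write $B_g(x,r)$ for open geodesic balls, $\B^m(z,r)$ for open Euclidean balls, $\g$ for Levi-Civita connections and $D$ for Euclidean derivatives. The set of smooth immersions is $\Imm(\Sigma;\R^d)$. Unless stated otherwise, constants $C$ and $O(\cdot)$ depend only on $n$ and $d$, and $C_j$ depends also on $j$.

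We identify the Grassmannian of $n$-planes in $\R^d$ with the set of orthogonal projections of rank $n$, and write $P^\perp=\Id-P$. If $P$ is the tangent plane of $\vPhi$, then $|dP|\leq C|\vII_{\vPhi}|$, and $\vII_{\vPhi}=\g d\vPhi$ for the connection of $g_{\vPhi}$. If $G=(G^1,\dots,G^n)$ are coordinates with inverse $\vp$, their Christoffel symbols $\Gamma$ satisfy
\begin{equation}\label{eq:Gamma}
\Gamma^l=-\vp^*\g dG^l,\qquad D^2(f\circ\vp)=\vp^*\g df+\sum_l\Gamma^l\,\partial_l(f\circ\vp).
\end{equation}

\subsection{Bounded solutions of $d\eta=d\theta$}

\begin{theorem}[Bourgain--Brezis {\cite[Theorem 5]{BB}}]\label{th:BB}
Let $n\geq2$. For every $1$-form $X\in W^{1,n}(\R^n)$ there is a $1$-form $Y$ such that $dY=dX$ and $\|Y\|_{L^\infty}+\|DY\|_{L^n}\leq C(n)\|dX\|_{L^n}$.
\end{theorem}

\begin{lemma}\label{lm:BB}
Every $1$-form $\theta\in W^{1,n}(\B^n(0,r))$ can be written $\theta=dy+\eta$ with $y\in W^{2,n}$ and
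\[
\|\eta\|_{L^\infty}+\|D\eta\|_{L^n}\leq C(n)\,\|d\theta\|_{L^n(\B^n(0,r))}.
\]
If $\theta$ is smooth, there is such a decomposition on $\B^n(0,5r/6)$ with $y$ and $\eta$ smooth.
\end{lemma}

\begin{proof}
By scaling, let $r=1$. The homotopy operator of Iwaniec--Lutoborski \cite{IL}, which is bounded from $L^n$ to $W^{1,n}$ on a ball, gives $X$ with $dX=d\theta$ and $\|X\|_{W^{1,n}}\leq C\|d\theta\|_{L^n}$. Extend $X$ to $\R^n$, apply Theorem \ref{th:BB}, and let $\eta$ be the restriction of $Y$. Then $\theta-\eta$ is closed, hence exact.

Suppose that $\theta$ is smooth. We may assume $d\theta\neq0$. Denoting mollifications by an index $t$, we have $\theta=dy_t+(\eta_t+\theta-\theta_t)$ on the smaller ball, where $\theta-\theta_t\to0$ in $C^1$. Take $t$ small.
\end{proof}

\subsection{Two criteria for injectivity}

\begin{lemma}\label{lm:inj}
Let $B\subset\R^n$ be a ball and let $f\in W^{2,n}(B;\R^m)$ satisfy $|Df\,\xi|\geq c|\xi|$ for all $\xi$, almost everywhere. Then
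$|f(z)-f(z')|\geq\big(c-C(n,m)\|D^2f\|_{L^n(B)}\big)|z-z'|$ for all $z,z'\in B$.
\end{lemma}

\begin{proof}
The convex set $W=B\cap\B^n(z,2|z-z'|)$ has diameter and inradius comparable to $|z-z'|$. Let $L$ be the mean of $Df$ on $W$. The Sobolev--Poincar\'e inequality gives $(\fint_W|Df-L|^{2n})^{1/2n}\leq C\|D^2f\|_{L^n}$. Hence $|L\xi|\geq(c-C\|D^2f\|_{L^n})|\xi|$. Morrey's inequality gives $|f(z)-f(z')-L(z-z')|\leq C\|D^2f\|_{L^n}|z-z'|$.
\end{proof}

\begin{lemma}\label{lm:lift}
Let $B_g(x,R)$ be a relatively compact ball in a Riemannian $n$-manifold. Let $G\colon B_g(x,R)\to\R^n$ be smooth, with $G(x)=0$ and $\Lambda^{-1}|\xi|\leq|dG(\xi)|\leq\Lambda|\xi|$ for some $\Lambda\geq1$. There is a smooth embedding $\vp\colon\B^n(0,R/\Lambda)\to B_g(x,R)$ with $\vp(0)=x$ and $G\circ\vp=\Id$. Its image contains $B_g(x,R/\Lambda^2)$, and on this ball $|G|\geq\Lambda^{-1}\dist_g(x,\cdot)$.
\end{lemma}

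\begin{proof}
The map $G$ is a local diffeomorphism. The lift from $x$ of a segment $[0,z]$ has length at most $\Lambda|z|<R$, so it stays in a compact subset of the ball and exists up to $z$. Its endpoint defines the smooth right inverse $\vp$, which is $\Lambda$-Lipschitz. If a path $\gamma$ from $x$ has length less than $R/\Lambda^2$, then $G\circ\gamma$ stays in $\B^n(0,R/\Lambda)$, and $\gamma=\vp\circ G\circ\gamma$ by uniqueness of lifts.
\end{proof}

\subsection{Convergence of immersions}

We use \cite[Theorem 1.3]{Breuning}, in the version for open subsets of $\R^d$ given in the same paper.

\begin{theorem}[Breuning]\label{th:Breuning}
Let $O\subset\R^d$ be open and let $f_k\colon N_k\to O$ be proper smooth immersions of $n$-manifolds. Assume that, over each compact subset of $O$, the volume and each $|\g^j\vII_{f_k}|$, $j\geq0$, are bounded independently of $k$. Up to a subsequence, there exist a proper immersion $f\colon N\to O$, with $N$ possibly empty or disconnected, open sets $U_k$ exhausting $N$, and embeddings $F_k\colon U_k\to N_k$, such that $f_k\circ F_k\to f$ in $C^\infty_{\loc}$ and $\sup_{U_k}|f_k\circ F_k-f|\to0$. For each compact $K\subset O$ we have $f_k^{-1}(K)\subset F_k(U_k)$ for $k$ large.
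\end{theorem}

\section{Construction of one chart}\label{sec:chart}

In this section $n\geq2$, $\vPhi\in\Imm(\Sigma;\R^d)$ and $g=g_{\vPhi}$. We call \emph{admissible chart of radius $R$ at $x$} a smooth embedding $\vp\colon\B^n(0,R)\to\Sigma$ such that
\[
\vp(0)=x,\qquad\tfrac14\,\geu\leq\vp^*g\leq4\,\geu,\qquad\|\Gamma\|_{L^n(\B^n(0,R))}\leq1 .
\]
Restrictions to smaller concentric balls are admissible. Whenever $\B^n(z,t)\subset\B^n(0,R)$, we have
\begin{equation}\label{eq:balls}
B_g(\vp(z),t/2)\subset\vp(\B^n(z,t))\subset B_g(\vp(z),2t).
\end{equation}

\subsection{Smoothing at a prescribed scale}

\begin{proposition}\label{pr:smoothing}
There exists $\eps_1=\eps_1(n,d)>0$ with the following property. Let $\Omega'\subset\Omega$ be relatively compact open subsets of $\Sigma$, and let $\rho\colon\Sigma\to(0,\infty)$ be $1$-Lipschitz. Assume that there is an admissible chart of radius $\rho(x)/2$ at every $x\in\Omega$, and that for every $x\in\Omega'$,
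\[
B_g(x,\rho(x))\subset\Omega,\qquad e(x)\coloneqq\|\vII_{\vPhi}\|_{L^n(B_g(x,\rho(x)/10))}\leq\eps_1 .
\]
Then there exists $\vPsi\in\Imm(\Omega';\R^d)$ such that
\begin{gather}
|\vPsi-\vPhi|\leq Ce\rho,\qquad|g_{\vPsi}-g|_g\leq Ce,\qquad|(\g^{g_{\vPsi}})^j\vII_{\vPsi}|\leq C_j\,e\,\rho^{-1-j}\quad(j\geq0),\label{eq:sm1}\\
\int_{\Omega'}|\g^gd\vPsi|^n\,d\vol_g\leq C\int_\Omega|\vII_{\vPhi}|^n\,d\vol_g.\label{eq:sm2}
\end{gather}
Moreover, $d\vPsi$ is homotopic to $d\vPhi$ through injective bundle maps $T\Omega'\to\R^d$.
\end{proposition}

\subsubsection*{Ideas of the proof.}
We rotate the tangent plane at each point onto its average at scale $\rho$. This turns $d\vPhi$ into a form $\omega$ which induces exactly the metric $g$ and takes values in a slowly varying plane, but is no longer closed. Lemma \ref{lm:BB} gives a map $y$ with $dy$ uniformly close to $\omega$. Its image is locally a Lipschitz graph, which we smooth by Reifenberg's projections \cite{Reifenberg}.

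\begin{proof}
\textit{Step 1: Partition of unity.}
Put $r=10^{-4}\rho$. Choose a maximal family of points $x_a\in\Omega$ such that the balls $B_g(x_a,r_a/10)$ are disjoint, where $r_a=r(x_a)$. The family is finite, and the balls $B_g(x_a,r_a/4)$ cover $\Omega$. Let $\vp_a$ be the admissible chart at $x_a$. Fix a smooth $\zeta\colon[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The functions $\zeta_a=\zeta(|\vp_a^{-1}|/r_a)$ are supported within distance $4r_a$ of $x_a$, and $\sum\zeta_a\geq1$ on $\Omega$ by \eqref{eq:balls}. Let $\chi_a=\zeta_a/\sum_b\zeta_b$.

To write the estimates, we fix $x_0\in\Omega'$ with admissible chart $\vp_0$, and rescale so that $r(x_0)=1$. \emph{The objects constructed below do not depend on $x_0$.} We write $B_t=B_g(x_0,t)$ and $e=e(x_0)=\|\vII_{\vPhi}\|_{L^n(B_{1000})}$. On $B_{1000}$ we have $0.9\leq r\leq1.1$. Comparing volumes in the chart $\vp_0$, we see that $B_{200}$ contains at most $C$ points $x_a$. With \eqref{eq:Gamma}, this gives
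\begin{equation}\label{eq:chi}
\|d\chi_a\|_{L^\infty(B_{100})}+\|\g d\chi_a\|_{L^n(B_{100})}\leq C.
\end{equation}

\textit{Step 2: Averaging the tangent plane.}
Let $P$ be the tangent plane of $\vPhi$ and let $\vartheta$ be a standard mollifier supported in $\B^n(0,1)$. For $t\in[0,1]$, set
\[
P^a_t(x)=\int P\big(\vp_a(\vp_a^{-1}(x)+t\,r_a\,\xi)\big)\,\vartheta(\xi)\,d\xi,\qquad Q_t=\sum_a\chi_aP^a_t .
\]
Then $Q$ is smooth on $B_{100}\times[0,1]$ and $Q_0=P$. Let $f=|D(P\circ\vp_0)|$ on $\B^n(0,500)$, extended by zero, so that $\|f\|_{L^n}\leq Ce$. Let $Mf$ be its maximal function. For $x=\vp_0(z)\in B_{100}$ and $t\in(0,1]$, H\"older's inequality gives
\begin{equation}\label{eq:m}
m(t)\coloneqq\fint_{\B^n(z,5t)}f\leq\min\big(Mf(z),\,Ce/t\big).
\end{equation}
Let $\hat P$ be the mean of $P\circ\vp_0$ on $\B^n(z,5t)$. If $x$ lies in the support of $\chi_a$, then $P^a_t(x)$ only involves values of $P$ in $\vp_0(\B^n(z,5t))$, by \eqref{eq:balls}. The transition maps and their inverses have bounded derivatives. Differentiating under the integral and using the Poincar\'e inequality, we get at $x$
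\[
|dP^a_t|+|\partial_tP^a_t|\leq Cm(t),\qquad|P^a_t-\hat P|\leq C\fint_{\B^n(z,5t)}|P\circ\vp_0-\hat P|\leq C\,t\,m(t)\leq Ce .
\]
In particular, $\hat P$ and $Q_t$ lie within $Ce$ of the Grassmannian. For $\eps_1$ small, the nearest point $P_t$ to $Q_t$ in the Grassmannian is therefore a smooth function of $(x,t)$, with $P_0=P$. Since $\sum d\chi_a=0$, we have $dQ_t=\sum\chi_a\,dP^a_t+\sum(P^a_t-\hat P)\,d\chi_a$ at $x$. Hence
\begin{equation}\label{eq:Pt}
|dP_t|+|\partial_tP_t|\leq Cm(t),\qquad\text{and in particular}\qquad|dP_1|\leq Ce\quad\text{on }B_{100}.
\end{equation}

\textit{Step 3: Rotating the tangent plane.}
We use Kato's transport \cite{Kato}. With a dot for $\partial_t$, solve at each point
\[
\dot U_t=K_tU_t,\qquad U_0=\Id,\qquad K_t\coloneqq[\dot P_t,P_t].
\]
The matrix $K_t$ is antisymmetric and $[K_t,P_t]=\dot P_t$. So $U_t$ is orthogonal and $U_tPU_t^\top=P_t$. We claim that
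\begin{equation}\label{eq:U}
\|U_1-\Id\|_{W^{1,n}(B_{100})}\leq Ce .
\end{equation}
First, $|U_1-\Id|\leq C\int_0^1m(t)\,dt\leq CMf$. Next, let $V_t=U_t^\top dU_t$. Differentiating $P_1=U_1PU_1^\top$ gives $[V_1,P]=U_1^\top dP_1U_1-dP$. Thus the blocks $PV_1P^\perp$ and $P^\perp V_1P$ are bounded by $CMf$. For the two diagonal blocks, we compute
\[
\dot V_t=U_t^\top dK_t\,U_t=\big[U_t^\top d\dot P_t\,U_t,\,P\big]+U_t^\top[\dot P_t,dP_t]\,U_t .
\]
A commutator with $P$ has no diagonal blocks, so the term containing $d\dot P_t$ does not contribute. Since $V_0=0$, estimates \eqref{eq:Pt} and \eqref{eq:m} give, as in Hedberg's inequality \cite{Hedberg},
\[
|PV_1P|+|P^\perp V_1P^\perp|\leq C\int_0^\infty\min\big(Mf,\,Ce/t\big)^2\,dt\leq Ce\,Mf .
\]
Now \eqref{eq:U} follows from the maximal theorem in $L^n$.

Define the smooth $\R^d$-valued $1$-form $\omega=U_1\,d\vPhi$. On $B_{100}$ it satisfies
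\begin{equation}\label{eq:omega}
|\omega(\xi)|=|\xi|_g,\qquad P_1\omega=\omega,\qquad\|\g\omega\|_{L^n}\leq Ce,\qquad\|d\omega\|_{L^n}\leq Ce .
\end{equation}

\textit{Step 4: Integrating $\omega$.}
Let $x_a\in B_{20}$. We apply Lemma \ref{lm:BB} to the components of $\vp_a^*\omega$ on $\B^n(0,3r_a)$. On $\vp_a(\B^n(0,5r_a/2))$ we obtain smooth $y_a$ and $\eta_a$ with
\[
\omega=dy_a+\eta_a,\qquad y_a(x_a)=\vPhi(x_a),\qquad\|\eta_a\|_{L^\infty}+\|\g\eta_a\|_{L^n}\leq Ce .
\]
Here we used $\|\Gamma\|_{L^n}\leq1$ to pass from $D\eta_a$ to $\g\eta_a$. The map $v_a=y_a-\vPhi$ has differential $(U_1-\Id)d\vPhi-\eta_a$. By \eqref{eq:U} and the Sobolev and Morrey inequalities in the chart $\vp_a$,
\[
\|v_a\|_{L^\infty}+\|dv_a\|_{L^{2n}}+\|\g dv_a\|_{L^n}\leq Ce .
\]
Set $y=\sum\chi_ay_a=\vPhi+\sum\chi_av_a$. Then $dy-\omega=\sum v_a\,d\chi_a-\sum\chi_a\eta_a$. With \eqref{eq:chi}, we get on $B_{15}$
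\begin{equation}\label{eq:y}
\|y-\vPhi\|_{L^\infty}+\|dy-\omega\|_{L^\infty}+\|\g dy\|_{L^n}\leq Ce .
\end{equation}

\textit{Step 5: Smoothing the image.}
For $x_b\in B_6$, put $c_b=y(x_b)$ and $\Pi_b=P_1(x_b)$. By \eqref{eq:Pt}, \eqref{eq:omega} and \eqref{eq:y}, we have on $B_{15}$
\begin{equation}\label{eq:flat}
|P_1-\Pi_b|+|\Pi_b^\perp dy|+|\Pi_b^\perp(y-c_b)|\leq Ce .
\end{equation}
Lemma \ref{lm:lift}, applied to $\Pi_b(y-c_b)$ on $B_g(x_b,5r_b)$, then gives
\begin{equation}\label{eq:dist}
|y-c_b|=(1+O(e))\,\dist_g(x_b,\cdot)\qquad\text{on }B_g(x_b,4r_b).
\end{equation}
Define $T_b\colon\R^d\to\R^d$ by $T_b(w)=w-\zeta(|w-c_b|/r_b)\,\Pi_b^\perp(w-c_b)$. Number all the points $x_b$ by $b=1,2,\dots$, put $y^0=y$, and define successively
\[
y^b=T_b\circ y^{b-1}\ \text{ in }B_g(x_b,4r_b),\qquad y^b=y^{b-1}\ \text{ elsewhere}.
\]
Let $\vPsi$ be the last of these maps. At most $C$ of the steps affect $B_1$, and they all have $x_b\in B_6$.

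We check by induction that $y^b$ is smooth and satisfies \eqref{eq:y} on $B_1$. Suppose that this holds for $y^{b-1}$. By \eqref{eq:dist}, we have $|y^{b-1}-c_b|>2r_b$ where $3r_b\leq\dist_g(x_b,\cdot)<4r_b$. So $y^b=y^{b-1}$ there, and $y^b$ is smooth. By \eqref{eq:flat}, the map $v=\Pi_b^\perp(y^{b-1}-c_b)$ satisfies $\|v\|_{L^\infty}+\|dv\|_{L^\infty}+\|\g dv\|_{L^n}\leq Ce$. The same three norms of $\zeta(|y^{b-1}-c_b|/r_b)$ are at most $C$. The product rule completes the induction.

Thus $\vPsi$ satisfies \eqref{eq:y} on $B_1$. It is therefore an immersion, and the first two estimates of \eqref{eq:sm1} hold. The homotopy from $d\vPhi$ to $d\vPsi$ is $U_t\,d\vPhi$, followed by the segment from $\omega$ to $d\vPsi$.

\textit{Step 6: Curvature of $\vPsi$.}
Choose $a$ with $x_0\in B_g(x_a,r_a/4)$. By \eqref{eq:dist}, $|y^{a-1}-c_a|<r_a$ near $x_0$. Hence, near $x_0$, the map $y^a$ is a local diffeomorphism into the flat $n$-disc $Z$ of centre $c_a$, radius $r_a$ and direction $\Pi_a$. Moreover $\vPsi=T\circ y^a$ near $x_0$, where $T$ is the composition of the maps $T_b$ such that $b>a$ and $x_0\in B_g(x_b,4r_b)$. By \eqref{eq:flat}, the affine maps $w\mapsto\Pi_b^\perp(w-c_b)$ have norm at most $Ce$ in $C^1(Z)$. By induction on the number of factors, $\|T-\Id\|_{C^j(Z)}\leq C_je$ for all $j$. Since $\vPsi$ parametrizes a piece of $T(Z)$ near $x_0$, the third estimate of \eqref{eq:sm1} holds at $x_0$.

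\textit{Step 7: Proof of \eqref{eq:sm2}.}
We have shown the scale-invariant bound $\|\g^gd\vPsi\|_{L^n(B_g(x,r(x)))}\leq Ce(x)$ for all $x\in\Omega'$. As in Step 1, cover $\Omega'$ by balls $B_g(x_i',r(x_i'))$ with $x_i'\in\Omega'$ and with the balls $B_g(x'_i,r(x'_i)/10)$ disjoint. If $B_g(x_i',\rho(x_i')/10)$ meets $B_g(x_j',\rho(x_j')/10)$, then $\dist_g(x'_i,x'_j)<\frac29\rho(x'_i)$. Comparing volumes in the admissible chart at $x'_i$, we see that this happens for at most $C$ indices $j$. Hence $\sum_ie(x'_i)^n\leq C\int_\Omega|\vII_{\vPhi}|^n\,d\vol_g$.
\end{proof}

\subsection{Induction on the scale}

\begin{claim}\label{cl:growth}
Let $0<\kappa\leq\frac1{10}$. Theorem \ref{th:chart} holds, with constants depending also on $\kappa$, if we assume in addition that there is an admissible chart of radius $\kappa R/2$ at every point of $B_g(x,0.9R)$. The chart $\vp$ obtained is admissible.
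\end{claim}

\begin{proof}
Apply Proposition \ref{pr:smoothing} with $\rho=\kappa R$, $\Omega=B_g(x,0.9R)$ and $\Omega'=B_g(x,0.8R)$. By \eqref{eq:sm1}, the tangent plane of $\vPsi$ oscillates by at most $C\eps/\kappa$ on $\Omega'$. Let $G\colon\Omega'\to\R^n$ be the projection of $\vPsi-\vPsi(x)$ on the tangent plane of $\vPsi$ at $x$. For $\eps$ small, Lemma \ref{lm:lift} applies with $\Lambda=1+C\eps/\kappa$. It gives $\vp$ on $\B^n(0,R/2)$ with $|\vp^*g-\geu|\leq C\eps/\kappa$. By \eqref{eq:Gamma} and \eqref{eq:sm2}, we have $\|\Gamma\|_{L^n}\leq C\eps$, and then $\|D^2(\vPhi\circ\vp)\|_{L^n}\leq C\eps$. The bi-Lipschitz bound follows from Lemma \ref{lm:inj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:chart}]
For $x'\in B$, put $\ell(x')=R-\dist_g(x,x')$. Let $J$ be the set of $t>0$ such that there is an admissible chart of radius $t\,\ell(x')$ at every $x'\in B$. Since $g$ is smooth and $B$ is relatively compact, normal coordinates show that $J$ contains all small $t$.

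Let $t\in J$ with $t\leq\frac18$, let $x'\in B$, and put $R'=4t\,\ell(x')\leq\ell(x')/2$. On $B_g(x',R')$ we have $\ell\geq\ell(x')/2$, so each point of this ball has an admissible chart of radius $R'/8$. Claim \ref{cl:growth} with $\kappa=\frac1{10}$ gives an admissible chart of radius $R'/2=2t\,\ell(x')$ at $x'$, under a smallness condition on $\eps$ which does not depend on $t$. Hence $2t\in J$.

It follows that $\frac18\in J$. So every point of $B_g(x,0.9R)$ has an admissible chart of radius $R/80$, and Claim \ref{cl:growth} with $\kappa=\frac1{40}$ concludes the proof. Note that the final chart is admissible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graphs}]
Fix $z_0$ and $0<\eps\leq\eps_0$. Choose $R$ with $\|D^2u\|_{L^n(\B^n(z_0,2R))}\leq\eps$, and let $u_j$ be mollifications of $u$. On the graph of $u_j$, with $W=(1+|Du_j|^2)^{1/2}$, we have $|\vII|^n\,d\vol\leq W^{1-n}|D^2u_j|^n\,dz\leq|D^2u_j|^n\,dz$. The geodesic ball of radius $R$ centred over $z_0$ lies over $\B^n(z_0,R)$. Theorem \ref{th:chart} thus gives $(1+C_0\eps)$-bi-Lipschitz embeddings of $\B^n(0,R/2)$ into these graphs, sending $0$ to $(z_0,u_j(z_0))$. Since $u_j\to u$ locally uniformly, a subsequence converges to such an embedding into the graph of $u$. Its image is open in the graph, by invariance of domain.
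\end{proof}

\section{Atlas for weak immersions}\label{sec:atlas}

\subsection{Continuity of the metric}

Let $\vPhi\in\I_{0,n}(\Sigma;\R^d)$. Fix a smooth embedding $\iota\colon\Sigma\to\R^m$ and let $h=\iota^*\geu$. Write $g_{\vPhi}=h(A\,\cdot,A\,\cdot)$, where $A$ is a positive $h$-symmetric endomorphism of $T\Sigma$. Both $A$ and $A^{-1}$ lie in the algebra $W^{1,n}\cap L^\infty$. By dominated convergence,
\begin{equation}\label{eq:dom}
\text{if $f_j\to0$ in $W^{1,n}$ and $\sup_j\|f_j\|_{L^\infty}<\infty$, then $f_jA\to0$ in $W^{1,n}$.}
\end{equation}
We first make the remainder in Lemma \ref{lm:BB} continuous with respect to $A$.

\begin{lemma}\label{lm:frame}
There is a constant $C_A$ such that every $1$-form $\theta\in W^{1,n}(\Sigma)$ can be written $\theta=dy+\alpha\circ A$, where $\alpha$ is a continuous $1$-form and $\|y\|_{W^{2,n}}+\|\alpha\|_{C^0}+\|\alpha\|_{W^{1,n}}\leq C_A\|\theta\|_{W^{1,n}}$.
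\end{lemma}

\begin{proof}
Cover $\Sigma$ by finitely many coordinate balls, with a partition of unity $(\chi_a)$. On each of them, Lemma \ref{lm:BB} gives $\theta=dy_a+\eta_a$, and we take $y_a$ with mean zero. Put $y=\sum\chi_ay_a$. Then $\theta-dy=\sum\chi_a\eta_a-\sum y_a\,d\chi_a$ is controlled in $W^{1,n}\cap L^\infty$, and so is $\tilde\alpha=(\theta-dy)\circ A^{-1}$.

Let $\alpha$ be a mollification of $\tilde\alpha$. It is continuous and obeys the same bounds, up to a fixed factor. By \eqref{eq:dom}, we can choose it so that $\theta'=(\tilde\alpha-\alpha)\circ A$ satisfies $\|\theta'\|_{W^{1,n}}\leq\frac12\|\theta\|_{W^{1,n}}$. Thus $\theta=dy+\alpha\circ A+\theta'$. We repeat the argument with $\theta'$ and sum the resulting series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:atlas}]
Mollifying in local $h$-orthonormal frames, we find smooth $h$-symmetric endomorphisms $B_j\to A^{-1}$ in $W^{1,n}$, with $c^{-1}\Id\leq B_j\leq c\,\Id$ for a fixed $c$. By \eqref{eq:dom}, the $\R^m$-valued forms $\theta_j=d\iota\circ(B_jA-\Id)$ tend to $0$ in $W^{1,n}$. Lemma \ref{lm:frame} gives $\theta_j=dy_j+\alpha_j\circ A$, with $y_j\to0$ in $W^{2,n}$ and $\alpha_j\to0$ in $C^0$. In other words,
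\[
d(\iota+y_j)=(d\iota\circ B_j-\alpha_j)\circ A .
\]
Let $\pi$ be the nearest point retraction from a neighbourhood of $\iota(\Sigma)$ to $\Sigma$. Since $y_j\to0$ uniformly, the map $G=\pi\circ(\iota+y_j)$ is defined for $j$ large. It is Lipschitz, of class $W^{2,n}$ and uniformly close to the identity, and
\[
dG=b\circ A,\qquad b\coloneqq d\pi_{\iota+y_j}\circ(d\iota\circ B_j-\alpha_j).
\]
The bundle map $b$ is continuous. It is invertible for $j$ large, because it is then uniformly close to $B_j$. Fix such a $j$.

By Lemma \ref{lm:inj} on small coordinate balls, $G$ is locally bi-Lipschitz. It is therefore a local homeomorphism of a closed manifold, hence a covering. Being homotopic to the identity, it is a bi-Lipschitz homeomorphism. Let $F=G^{-1}$. Then $dF=(A^{-1}b^{-1})\circ F$. Composition with a bi-Lipschitz map preserves $W^{1,n}\cap L^\infty$, so $F\in W^{2,n}$ and $\vPhi\circ F\in\I_{0,n}$. Finally, for almost every $x$,
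\[
g_{\vPhi\circ F}(x)=h_{F(x)}\big(b(F(x))^{-1}\,\cdot\,,\ b(F(x))^{-1}\,\cdot\,\big),
\]
and the right-hand side is continuous.
\end{proof}

\subsection{Degeneration of harmonic coordinates}

\begin{proposition}\label{pr:harmonic}
Let $n\geq3$. There is a weak immersion $\vPhi\colon\B^n(0,\frac1{10})\to\R^{n+1}$, smooth away from $0$, with $D^2\vPhi\in L^{(n,q)}$ for every $q>2$ and hence $\vPhi\in W^{2,n}$, such that no $g_{\vPhi}$-harmonic map from a neighbourhood of $0$ to $\R^n$ is bi-Lipschitz.
\end{proposition}

\begin{proof}
Write $t=|z|$ and $\ell=\log(1/t)$. Set $\vPhi(z)=(f(t)z/t,\,f_0(t))$, where
\[
f(0)=f_0(0)=0,\qquad f'=(1-1/\ell)^{1/2},\qquad f_0'=\ell^{-1/2}.
\]
Then $g_{\vPhi}=dt^2+f^2g_{\s^{n-1}}$ and $f''<0$. Moreover $|D^2\vPhi|\leq Ct^{-1}\ell^{-1/2}$, which lies in $L^{(n,q)}$ for $q>2$ because $\int_0\ell^{-q/2}\,dt/t<\infty$.

Suppose that $y$ is harmonic and bi-Lipschitz near $0$, with $y(0)=0$. Its spherical mean $\bar y$ is Lipschitz and solves $(f^{n-1}\bar y')'=0$, so $\bar y=0$. The function $m(t)=\|y(t\,\cdot)\|_{L^2(\s^{n-1})}$ is Lipschitz and comparable to $t$. Since the first nonzero eigenvalue of $\s^{n-1}$ is $n-1$, the equation gives $(f^{n-1}m')'\geq(n-1)f^{n-3}m$. The function $W=f^{n+1}(m/f)'=f^{n-1}(m'f-mf')$ tends to $0$ at $0$, and
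\[
W'=f\,(f^{n-1}m')'-m\,(f^{n-1}f')'\geq mf^{n-2}\big[(n-1)(1-f'^2)-ff''\big]\geq c\,t^{n-1}/\ell .
\]
Hence $(m/f)'\geq c'/(t\ell)$ for some $c'>0$. This is not integrable at $0$, although $m/f$ is bounded.
\end{proof}

\section{Extrinsic estimates}\label{sec:extrinsic}

From now on $n\geq3$. In this section $\Sigma$ is closed, and $\vPhi\in\Imm(\Sigma;\R^d)$ satisfies $|\vPhi|\leq1$ and $\int_\Sigma|\vII_{\vPhi}|^n\,d\vol\leq E$. We fix a small $\delta=\delta(n,d)>0$. The constants in terms $O(\delta)$ do not depend on $\delta$.

\subsection{Concentration points}

\begin{proposition}\label{pr:model}
There exist points $p_1,\dots,p_N\in\R^d$ with $1\leq N\leq CE$, radii $r_1,\dots,r_N>0$, and $\vPsi\in\Imm(\Sigma;\R^d)$ with the following properties. Put
\[
\tau(w)=\min_i\big(|w-p_i|+r_i\big),\qquad e(x)=\|\vII_{\vPhi}\|_{L^n(B_{g_{\vPhi}}(x,\,\tau(\vPhi(x))/50))},
\]
and let $\g$ be the connection of $g_{\vPsi}$. Then $\tau(w)\leq5(|w|+1)$, $e\leq1$, and
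\begin{gather}
|\vPsi-\vPhi|\leq\delta\,\tau(\vPsi),\qquad(1-\delta)\,g_{\vPhi}\leq g_{\vPsi}\leq(1+\delta)\,g_{\vPhi},\label{eq:M1}\\
|\vII_{\vPsi}|\leq\frac{\delta}{2\,\tau(\vPsi)},\qquad|\g^j\vII_{\vPsi}|\leq C_j\,e\,\tau(\vPsi)^{-1-j}\quad(j\geq0),\label{eq:M2}\\
\int_\Sigma\big(|\vII_{\vPsi}|^n+|\g d\vPhi|^n\big)\,d\vol_{g_{\vPsi}}\leq CE.\label{eq:M3}
\end{gather}
Moreover, $d\vPsi$ and $d\vPhi$ are homotopic through injective bundle maps.
\end{proposition}

\begin{proof}
Let $\eps\leq\min(\eps_0,\eps_1,1)$ be small compared with $\delta$. Let $\nu$ be the image under $\vPhi$ of the measure $|\vII_{\vPhi}|^n\,d\vol$. Its mass exceeds $\eps^n$: otherwise Theorem \ref{th:chart} would apply for every $R$, and $\vPhi(\Sigma)$ would be unbounded. Put
\[
\sigma(w)=\sup\{s:\nu(\B^d(w,s))\leq\eps^n\}\leq|w|+1 .
\]
This function is positive, $1$-Lipschitz and tends to infinity at infinity, so $\inf\sigma>0$. The closed ball $B_w$ of centre $w$ and radius $\sigma(w)$ has mass at least $\eps^n$.

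We choose $p_1,p_2,\dots$ successively. Among the points $w$ such that $B_w$ misses $B_{p_1},\dots,B_{p_{i-1}}$, let $p_i$ be one at which $\sigma$ is at most twice its infimum over these points, and put $r_i=\sigma(p_i)$. The process stops after $N\leq E/\eps^n$ steps. Given $w$, let $i$ be the first index such that $B_{p_i}$ meets $B_w$. Then $r_i\leq2\sigma(w)$ and $|w-p_i|\leq3\sigma(w)$. Hence $\tau\leq5\sigma$.

The function $\rho=\tau(\vPhi)/5$ is $1$-Lipschitz, and $\|\vII_{\vPhi}\|_{L^n(B_{g_{\vPhi}}(x,\rho(x)))}\leq\eps$ for all $x$. Theorem \ref{th:chart} provides admissible charts of radius $\rho/2$, and we apply Proposition \ref{pr:smoothing} with $\Omega=\Omega'=\Sigma$. Since $\tau$ is $1$-Lipschitz, we have $\tau(\vPsi)=(1+O(\eps))\tau(\vPhi)$. So \eqref{eq:sm1} gives \eqref{eq:M1} and \eqref{eq:M2}. With $\Theta=\g^{g_{\vPsi}}-\g^{g_{\vPhi}}$, we have
\[
\g^{g_{\vPhi}}d\vPsi=\vII_{\vPsi}+d\vPsi\circ\Theta,\qquad\g^{g_{\vPsi}}d\vPhi=\vII_{\vPhi}-d\vPhi\circ\Theta .
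\]
The first sum is orthogonal, so \eqref{eq:sm2} bounds both $\vII_{\vPsi}$ and $\Theta$ in $L^n$. This proves \eqref{eq:M3}.
\end{proof}

\subsection{Level sets and volume growth}

For the rest of the section we use the metric $g_{\vPsi}$. Given $p\in\R^d$, put
\[
u=|\vPsi-p|,\qquad u^\perp=|(\vPsi-p)^\perp|,\qquad V(s)=s^{-n}\,\vol\{u<s\},
\]
where $\perp$ denotes the normal component. Thus $|\g u|^2=1-(u^\perp/u)^2$. An interval $[a,b]\subset(0,\infty)$ is called \emph{good} if $\tau(\vPsi)\geq u/2$ on $\{a\leq u\leq b\}$. By \eqref{eq:M2}, we then have $u\,|\vII_{\vPsi}|\leq\delta$ on this set.

\begin{lemma}\label{lm:levels}
Let $[a,b]$ be good.
\begin{enumerate}
\item The critical points of $u$ in $\{a\leq u\leq b\}$ are nondegenerate local minima. The flow line of $\g u/|\g u|^2$ issued from a noncritical point at level $s\in[a,b]$ reaches the level $b$, and along it $u^\perp\leq s+\delta u$.
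\item If $s\in[a,b]$ is a regular value, each component of $\{u=s\}$ has intrinsic diameter at most $Cs$ and area at most $Cs^{n-1}$.
\item If $s\in[a,b/2]$ is a regular value, then $\{u=s\}$ has at most $CV(b)$ components, and $u$ has at most $CV(b)$ critical points in $\{s<u\leq b/2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. We have $\g d(u^2/2)=g_{\vPsi}+\vII_{\vPsi}\cdot(\vPsi-p)\geq(1-\delta)g_{\vPsi}$, which gives the first assertion. Along $X=\g u/|\g u|^2$, the function $u$ grows at unit speed. The normal derivative of $(\vPsi-p)^\perp$ along $X$ is $-\vII_{\vPsi}(X,u\g u)$, of norm at most $\delta$. So $u^\perp$ grows at speed at most $\delta$. In particular $u-u^\perp$ increases, and the flow line stays away from the critical points.

2. The second fundamental form of $\{u=s\}$ in $\Sigma$ is at least $(1-\delta)/s$. By the Gauss equation, the sectional curvatures of this level are at least $((1-\delta)^2-2\delta^2)/s^2\geq1/(2s^2)$. Its dimension is $n-1\geq2$, so the theorems of Bonnet--Myers and Bishop apply.

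3. Start the flow from a component of $\{u=s\}$, or from the small level spheres around one of the critical points. By item 1, the flow lines sweep out an open and closed subset of $\{b/2<u<b\}$. Different choices give disjoint subsets, by uniqueness of the backward flow. Each subset contains a geodesic ball of radius $b/4$ centred at level $3b/4$, on which $|\vII_{\vPsi}|\leq2\delta/b$. Lemma \ref{lm:lift}, applied to the projection on the tangent plane at the centre, shows that this ball has volume at least $b^n/C$.
\end{proof}

\begin{proposition}\label{pr:volume}
For all $p\in\R^d$ and $s>0$, we have $V(s)\leq C(n,d,E)$.
\end{proposition}

\begin{proof}
Let $s$ be a regular value. We integrate $\Delta(u^2/2)\geq n-Cu|\vII_{\vPsi}|$ over $\{u<s\}$, and use \eqref{eq:M3} and Young's inequality. This gives
\[
V(s)\leq C\big(s^{1-n}\,\mathrm{area}\{u=s\}+E\big).
\]
In particular $V(s)\leq CE$ for $s>\max u$. Together with Lemma \ref{lm:levels} and the trivial bound $V(s)\leq\lambda^nV(\lambda s)$ for $\lambda\geq1$, it also gives $V\leq C(V(b)+E)$ on every good interval $[a,b]$.

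An interval is good as soon as it avoids the $N$ intervals $(|p-p_i|/2,\,2|p-p_i|)$. Hence, as the radius decreases from $2\max u$ to $s$, we cross at most $N+1$ good intervals. By the trivial bound, the remaining radii cost a factor at most $4^{nN}$ in total.
\end{proof}

\subsection{Coordinates on a neck}

\begin{proposition}\label{pr:neck}
Assume that $u$ has no critical value in $[a,b]$ and that $u/2\leq\tau(\vPsi)\leq2u$ on $\{a\leq u\leq b\}$. Let $a/\delta\leq a'<b/100$ and let $\Cr$ be a component of $\{a'<u<b\}$. There is a smooth embedding
\[
\psi\colon\Ar\coloneqq\{z\in\R^n:2a'<|z|<b/2\}\longrightarrow\Cr
\]
whose image contains $\Cr\cap\{4a'<u<b/4\}$, and a path of linear isometric maps $L(t)\colon\R^n\to\R^d$, such that
\begin{gather}
u(\psi(z))=(1+O(\delta))|z|,\qquad D(\vPsi\circ\psi)(z)=L(|z|)+O(\delta),\qquad|D^j(\vPsi\circ\psi)(z)|\leq C_j|z|^{1-j}\quad(j\geq1),\label{eq:N1}\\
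\int_{\Ar}|D^2(\vPhi\circ\psi)|^n\,dz\leq CE.\label{eq:N2}
\end{gather}
\end{proposition}

\begin{proof}
As there is no critical point, every flow line comes from the level $a$, and the levels of $u$ in $\Cr$ are connected. By Lemma \ref{lm:levels}, $u^\perp\leq2\delta u$ on $\Cr$. In particular $|\g u|\geq\frac12$, and \eqref{eq:M2} gives $|\g^ju|\leq C_ju^{1-j}$.

Let $\gamma$ be a flow line in $\Cr$, with $u(\gamma(t))=t$. Let $L(t)$ be the image under $d\vPsi$ of a parallel orthonormal frame along $\gamma$. Its derivative is given by $\vII_{\vPsi}(\gamma',\cdot)$, so that
\begin{equation}\label{eq:L}
|L'(t)|=O(\delta)/t,\qquad|L^{(j)}(t)|\leq C_j\,e(\gamma(t))\,t^{-j}\quad(j\geq1).
\end{equation}
By the diameter bound in Lemma \ref{lm:levels}, the tangent plane of $\vPsi$ on $\Cr\cap\{u=t\}$ is within $O(\delta)$ of the range of $L(t)$. Hence the map $G=L(u)^\top(\vPsi-p)\colon\Cr\to\R^n$ satisfies
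\[
|G|=(1+O(\delta))u,\qquad d\vPsi=L(u)\,dG+O(\delta),\qquad|\g^jG|\leq C_ju^{1-j}.
\]
So $G\colon G^{-1}(\Ar)\to\Ar$ is a proper local diffeomorphism, hence a covering. Since $n\geq3$, the annulus $\Ar$ is simply connected, and each component of $G^{-1}(\Ar)$ is mapped diffeomorphically onto it. Each component contains a point where $|G|=\sqrt{a'b}$, and so meets the connected set $\Cr\cap\{4a'<u<b/4\}\subset G^{-1}(\Ar)$. Thus there is only one component. The inverse $\psi$ of $G$ satisfies \eqref{eq:N1}.

By \eqref{eq:L}, we have $|\g dG|\leq C|\vII_{\vPsi}|+Ce(\gamma(u))/u$. The ball which defines $e(\gamma(t))$ lies in $\{t/2<u<2t\}$, because $\tau(\vPhi)\leq4t$ at $\gamma(t)$. The coarea formula, the area bound of Lemma \ref{lm:levels} and Fubini's theorem give
\[
\int_{\Cr}\frac{e(\gamma(u))^n}{u^n}\,d\vol\leq C\int_{a'}^b\left(\int_{\{t/2<u<2t\}}|\vII_{\vPhi}|^n\,d\vol_{g_{\vPhi}}\right)\frac{dt}t\leq CE .
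\]
Now \eqref{eq:N2} follows from \eqref{eq:Gamma} and \eqref{eq:M3}.
\end{proof}

\section{Closure of the set of smooth immersions under an $L^n$ bound}\label{sec:closure}

Let $(\vPhi_k)$ be as in Theorem \ref{th:compactness}. Proposition \ref{pr:model} provides $\vPsi_k$, $\tau_k$, $p_{i,k}$ and $r_{i,k}$. We pass to subsequences without further mention, and always take $k$ large. In particular $N$ does not depend on $k$.

\subsection{The tree of scales}

A vertex $v$ is a sequence $(p_k^v,s_k^v)$, and the root is $(0,1)$. Given a vertex, we may assume that $(p_{i,k}-p_k^v)/s_k^v$ converges in $\R^d\cup\{\infty\}$ and that $r_{i,k}/s_k^v$ converges in $[0,\infty]$, for every $i$. The \emph{cluster} at $q\in\R^d$ is the set of indices for which these limits are $q$ and $0$. Let $Q_v$ be the finite set of points with a nonempty cluster. On compact subsets of $\R^d\setminus Q_v$, the functions
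\[
\tau_k^v(w)\coloneqq\tau_k(p_k^v+s_k^vw)/s_k^v
\]
are bounded below by positive constants.

To each $q\in Q_v$, with cluster $I$, we attach a child $v'$ as follows. Put
\[
p_k^{v'}=p_{\min I,k},\qquad a_k=\max_{i\in I}\big(|p_{i,k}-p_k^{v'}|+r_{i,k}\big)=o(s_k^v),\qquad u_k=|\vPsi_k-p_k^{v'}| .
\]
There is $\beta_0>0$ such that $|p_{i,k}-p_k^{v'}|+r_{i,k}\geq2\beta_0s_k^v$ for all $i\notin I$. Therefore
\begin{equation}\label{eq:good}
u_k/2\leq\tau_k(\vPsi_k)\leq2u_k\qquad\text{on }\{2a_k\leq u_k\leq\beta_0s_k^v\}.
\end{equation}
By Lemma \ref{lm:levels} and Proposition \ref{pr:volume}, the number of critical values of $u_k$ in $(2a_k,\beta_0s_k^v/2]$ is bounded. We may assume that it is constant and that, listed in increasing order, their ratios to $s_k^v$ converge. Call such a value \emph{small} if its ratio tends to $0$. Let $s_k^{v'}$ be the largest small critical value, or $2a_k$ if there is none. Then $s_k^{v'}/s_k^v\to0$, and for every sufficiently small $\beta>0$,
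\begin{equation}\label{eq:nocrit}
u_k\text{ has no critical value in }[2s_k^{v'},\,8\beta s_k^v].
\end{equation}
The clusters of $v'$ are contained in $I$, and $Q_{v'}\subset\overline{\B^d(0,1/2)}$. At every vertex we have $\tau_k^v(w)\leq5(|w|+1)$.

\begin{claim}
The tree $\Tr$ obtained by repeating this construction is finite.
\end{claim}

\begin{proof}
Suppose that $s_k^{v'}/a_k$ is bounded. An index realizing the maximum in $a_k$, which we may take independent of $k$, does not belong to the cluster of $v'$ at $0$. This is the only cluster that can contain $\min I$. So all clusters of $v'$ are proper subsets of $I$.

Suppose instead that $s_k^{v'}/a_k\to\infty$. Then $s_k^{v'}$ is a critical value, and $I$ is the only cluster of $v'$. The next step uses the same $a_k$ and $u_k$, and has fewer small critical values.

Along a branch, the second case can thus occur only finitely many times in a row, and the first at most $N$ times. Each vertex has at most $N$ children.
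\end{proof}

The set $\vPhi_k(\Sigma_k)$ is connected and has diameter $1$, so it contains a point $\vPhi_k(x_k)$ at distance at least $c(N)>0$ from all the $p_{i,k}$. By \eqref{eq:M1}, $\tau_k(\vPsi_k(x_k))\geq c(N)/2$. Hence $\vPsi_k(x_k)$ stays at a positive distance from $Q_o$. We fix $\beta\leq\delta/16$ so small that this distance exceeds $10\beta$, that $8\beta\leq\beta_0$ and \eqref{eq:nocrit} hold for all edges, and that the balls $\B^d(q,10\beta)$, $q\in Q_v$, are disjoint for each $v$.

\subsection{Convergence away from finitely many points}

Fix a vertex $v$. By \eqref{eq:M2} and Proposition \ref{pr:volume}, Theorem \ref{th:Breuning} applies to the immersions $(\vPsi_k-p_k^v)/s_k^v$ over $\R^d\setminus Q_v$. We obtain a proper immersion $\vPsi_v\colon N_v\to\R^d\setminus Q_v$ and embeddings $F_k^v$ such that
\begin{equation}\label{eq:smoothcv}
(\vPsi_k\circ F_k^v-p_k^v)/s_k^v\longrightarrow\vPsi_v\qquad\text{in }C^\infty_{\loc}(N_v).
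\end{equation}
At the root, $\vPsi_o$ is bounded by \eqref{eq:M1}, and $N_o\neq\emptyset$ because of the points $x_k$.

By \eqref{eq:M1}, \eqref{eq:M3}, \eqref{eq:smoothcv} and the upper bound on $\tau_k^v$, the maps $(\vPhi_k\circ F_k^v-p_k^v)/s_k^v$ are bounded in $W^{2,n}_{\loc}(N_v)$ and in $W^{1,\infty}_{\loc}(N_v)$. Let $\vPhi_v$ be their weak limit. The first derivatives converge strongly in every $L^p_{\loc}$ with $p<\infty$, so $(1-\delta)g_{\vPhi_v}\leq g_{\vPsi_v}\leq(1+\delta)g_{\vPhi_v}$ almost everywhere.

\subsection{Analysis of the singularities}

\begin{proof}[Proof of Theorem \ref{th:bubbles}]
\textit{Step 1: The ends.}
Let $v'$ be the child of $v$ at $q$. By \eqref{eq:good} and \eqref{eq:nocrit}, Proposition \ref{pr:neck} applies with $a=2s_k^{v'}$, $a'=s_k^{v'}/(8\beta)$ and $b=8\beta s_k^v$. The number of components $\Cr$ is bounded, by Lemma \ref{lm:levels} and Proposition \ref{pr:volume}, and we take it constant. For each of them we get an embedding $\psi_k$ of $\{s_k^{v'}/(4\beta)<|z|<4\beta s_k^v\}$. The images are disjoint and cover $\{s_k^{v'}/(2\beta)<u_k<2\beta s_k^v\}$. By \eqref{eq:N1} and \eqref{eq:smoothcv}, we have limits in $C^\infty_{\loc}$,
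\begin{align*}
(F_k^v)^{-1}\circ\psi_k(s_k^v\,\cdot)&\longrightarrow\psi^-\colon\{0<|z|<4\beta\}\to N_v,\\
(F_k^{v'})^{-1}\circ\psi_k(s_k^{v'}\,\cdot)&\longrightarrow\psi^+\colon\{|z|>1/(4\beta)\}\to N_{v'}.
\end{align*}
These limits are local diffeomorphisms, and they are limits of embeddings with disjoint images. Hence they are embeddings with disjoint images. They satisfy
\[
|\vPsi_v(\psi^-(z))-q|=(1+O(\delta))|z|,\qquad|\vPsi_{v'}(\psi^+(z))|=(1+O(\delta))|z| .
\]
The maps $\psi^-$ cover $\{0<|\vPsi_v-q|<\beta\}$, and the maps $\psi^+$ cover $\{|\vPsi_{v'}|>1/\beta\}$. Charts coming from different edges are disjoint by the choice of $\beta$. Since each $\vPsi_v$ is proper, removing from $N_v$ all the sets $\psi^-(\{|z|<\beta\})$ and $\psi^+(\{|z|>1/\beta\})$ leaves a compact set $K_v$.

\textit{Step 2: Removing the singularities.}
Let $\Sigma_v$ be the smooth manifold obtained from $N_v$ by adding the point $z=0$ to each chart $\psi^-$. We pair this ball with the end $\psi^+$ which comes from the same $\psi_k$. This gives item 1. By \eqref{eq:N1}, \eqref{eq:N2} and lower semicontinuity, the map $\vPhi_v\circ\psi^-$ is Lipschitz on the punctured ball, its metric is comparable to $\geu$, and its Hessian lies in $L^n$. A point is removable for $W^{1,n}$ functions. So $\vPhi_v$ extends to a map on $\Sigma_v$ which is locally of class $\I_{0,n}$, with value $q$ at the added point.

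\textit{Step 3: Gluing.}
On $\{\beta/2\leq|z|\leq3\beta\}$, the maps $H_k=(s_k^v)^{-1}\,\psi_k^{-1}\circ F_k^v\circ\psi^-$ converge smoothly to the identity. With the cut-off $\zeta$ of Section \ref{sec:chart}, we redefine
\[
F_k^v(\psi^-(z))=\psi_k\Big(s_k^v\big[z+(1-\zeta(|z|/\beta))(H_k(z)-z)\big]\Big)\qquad\text{for }t_k^{v'}/\beta<|z|\leq2\beta .
\]
This equals $\psi_k(s_k^vz)$ for $|z|\leq\beta$. In the same way, interpolating on $\{1/(2\beta)\leq|z|\leq1/\beta\}$, we arrange that $F_k^{v'}(\psi^+(z))=\psi_k(s_k^{v'}z)$ for $1/\beta\leq|z|<\beta/t_k^{v'}$. On compact sets, these changes amount to composing with maps which tend smoothly to the identity. They do not affect the limits $\vPsi_v$ and $\vPhi_v$.

The two definitions agree on each neck, so the maps $F_k^v$ define a local diffeomorphism $F_k\colon M_k\to\Sigma_k$. It is a covering, since $M_k$ is closed and $\Sigma_k$ is connected. Consider the part of $M_k$ on which $F_k$ is not given by the original embedding $F_k^o$. The map $\vPsi_k\circ F_k$ sends it into the $3\beta$-neighbourhood of $Q_o$. Hence $x_k$ has a single preimage, and $F_k$ is a diffeomorphism. This proves items 2 and 3. Item 4 follows from \eqref{eq:M1}, \eqref{eq:N1} and \eqref{eq:N2}, which are invariant under scaling.
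\end{proof}

\begin{proof}[Proof of Theorem \ref{th:compactness}]
Take $\Sigma_\infty=\Sigma_o$, $S=S_o$ and $\vPhi_\infty=\vPhi_o$, with any smooth metric $h$. Let $\Omega_k$ be the part of $\Sigma_o$ which is kept in $M_k$. The manifold $\Sigma_o$ has no ends, so it is closed. Item 1 follows from items 3 and 4 of Theorem \ref{th:bubbles} and from \eqref{eq:M1}. Item 3 follows from Lemma \ref{lm:inj}.

For $0<\eta<\beta$, let $K^\eta$ be the complement in $\Sigma_\infty$ of the balls $\{|z|<\eta\}$. On $K^\eta$ the maps converge uniformly and the volumes converge. For $k$ large, $\vPsi_k$ sends $\Sigma_k\setminus F_k(K^\eta)$ into the $2\eta$-neighbourhood of $\vPhi_\infty(S)\subset Q_o$. Indeed, as $\Sigma_k$ is connected, each component of this set contains part of a neck attached to $\Sigma_o$. By Proposition \ref{pr:volume}, the set has volume at most $C(n,d,E)\eta^n$. On it we have $\tau_k(\vPsi_k)\leq3\eta$, so $\vPhi_k$ sends it into the $4\eta$-neighbourhood of $\vPhi_\infty(S)$, by \eqref{eq:M1}. Letting $\eta\to0$ proves item 2.
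\end{proof}

\subsection{Finiteness}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
It suffices to show that every sequence satisfying \eqref{eq:energy} has two terms which are equivalent in the sense of the statement. We normalize the sequence and apply Theorem \ref{th:bubbles}. The manifolds $M_k$ differ only by the lengths of their necks. So they can be identified with a single manifold $M$, by diffeomorphisms which are the identity near the sets $K_v$ and radial on the necks. This proves the first assertion.

By Hirsch's theorem \cite{Hirsch}, two immersions of $M$ into $\R^d$, $d>n$, are regularly homotopic if their differentials are homotopic through injective bundle maps. By Proposition \ref{pr:model}, we may replace $\vPhi_k$ by $\vPsi_k$.

On $K_v$, the forms $d(\vPsi_k\circ F_k)/s_k^v$ converge uniformly to $d\vPsi_v$. On a neck they are, in the coordinate $z$, within $O(\delta)$ of a path $L_k$ in the Stiefel manifold of $n$-frames in $\R^d$, evaluated at the radius. We may assume that $L_k$ converges at both ends of each neck. Fix on $K_v$ an injective bundle map $\xi_v$ within $O(\delta)$ of $d\vPsi_v$ and equal to these limits on the boundary spheres. By linear interpolation, $d(\vPsi_k\circ F_k)$ is homotopic to a bundle map which, up to a positive scalar factor, equals $\xi_v$ on $K_v$ and is given on each neck by a path $\tilde L_k$ with endpoints independent of $k$.

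Positive scalar factors do not affect the homotopy class. Neither do the differentials of the radial identifications, since they are symmetric and positive definite, and scalar at the ends of the necks. The class on $M$ therefore depends only on the homotopy classes of the paths $\tilde L_k$ with fixed endpoints. The fundamental group of the Stiefel manifold has at most two elements, so only finitely many classes occur along the sequence.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Anderson} M.~T. Anderson, \emph{The compactification of a minimal submanifold in Euclidean space by the Gauss map}, IH\'ES preprint, 1984.
\bibitem{AC} M.~T. Anderson and J. Cheeger, \emph{Diffeomorphism finiteness for manifolds with Ricci curvature and $L^{n/2}$-norm of curvature bounded}, Geom. Funct. Anal. 1 (1991), 231--252.
\bibitem{BZ} Y. Bi and J. Zhou, \emph{Bi-Lipschitz regularity of 2-varifolds with the critical Allard condition}, arXiv:2212.03043.
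\bibitem{BB} J. Bourgain and H. Brezis, \emph{New estimates for elliptic equations and Hodge type systems}, J. Eur. Math. Soc. 9 (2007), 277--315.
\bibitem{Breuning} P. Breuning, \emph{Immersions with bounded second fundamental form}, J. Geom. Anal. 25 (2015), 1344--1386; arXiv:1201.4562.
\bibitem{CKM} O. Chodosh, D. Ketover and D. Maximo, \emph{Minimal hypersurfaces with bounded index}, Invent. Math. 209 (2017), 617--664.
\bibitem{Cooper} A.~A. Cooper, \emph{A compactness theorem for the second fundamental form}, arXiv:1006.5697.
\bibitem{Corlette} K. Corlette, \emph{Immersions with bounded curvature}, Geom. Dedicata 33 (1990), 153--161.
\bibitem{DZ} Q. Ding and L. Zhang, \emph{Topology of complete minimal submanifolds in $\R^{n+m}$ with finite total curvature}, arXiv:2602.12646.
\bibitem{Hedberg} L.~I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972), 505--510.
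\bibitem{Helein} F. H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, 2nd ed., Cambridge University Press, 2002.
\bibitem{Hirsch} M.~W. Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. 93 (1959), 242--276.
\bibitem{IL} T. Iwaniec and A. Lutoborski, \emph{Integral estimates for null Lagrangians}, Arch. Rational Mech. Anal. 125 (1993), 25--79.
\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1966.
\bibitem{Lan} T. Lan, \emph{Regularity of critical immersions for scale-invariant curvature energies in even dimensions}, arXiv:2609.39606.
\bibitem{Langer} J. Langer, \emph{A compactness theorem for surfaces with $L_p$-bounded second fundamental form}, Math. Ann. 270 (1985), 223--234.
\bibitem{MR1} D. Martino and T. Rivi\`ere, \emph{Construction of harmonic coordinates for weak immersions}, arXiv:2510.10601.
\bibitem{MR2} D. Martino and T. Rivi\`ere, \emph{Weak immersions with second fundamental form in a critical Sobolev space}, arXiv:2510.10594.
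\bibitem{MoRi} A. Mondino and T. Rivi\`ere, \emph{Immersed spheres of finite total curvature into manifolds}, Adv. Calc. Var. 7 (2014), 493--538.
\bibitem{MS} S. M\"uller and V. \v{S}ver\'ak, \emph{On surfaces of finite total curvature}, J. Differential Geom. 42 (1995), 229--258.
\bibitem{Reifenberg} E.~R. Reifenberg, \emph{Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type}, Acta Math. 104 (1960), 1--92.
\bibitem{Semmes} S. Semmes, \emph{Chord-arc surfaces with small constant, II: good parameterizations}, Adv. Math. 88 (1991), 170--199.
\bibitem{Toro94} T. Toro, \emph{Surfaces with generalized second fundamental form in $L^2$ are Lipschitz manifolds}, J. Differential Geom. 39 (1994), 65--101.
\bibitem{Toro95} T. Toro, \emph{Geometric conditions and existence of bi-Lipschitz parameterizations}, Duke Math. J. 77 (1995), 193--227.
\end{thebibliography}

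\end{document}
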